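\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,paralist}

\newcommand\R{\mathbb{R}}
\newcommand\conv{\operatorname{conv}}
\newcommand\aff{\operatorname{aff}}
\newcommand\D{\mathcal{D}}
\newcommand\dpr{\delta^{\mathrm{pr}}}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Liftability of polytope skeleta}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{dimensional ambiguity, projections of polytopes, simple polytopes,
wedge products, permutahedra, polytopal graphs}

\begin{document}

\begin{abstract}\noindent
We prove that every polytope with the $2$-skeleton of a simple polytope $P$ is
an affine image of a realization of $P$. More generally, this holds for
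$k$-skeleta whenever the $(k-2)$-faces of $P$ are simple. Hence, for $k\ge2$,
projection is the only source of dimensional ambiguity of simple polytopes, and
the known obstructions to projections exclude all polytopes with the given
skeleton. We determine the dimensions in which the low-dimensional skeleta of
products of simplices, of wedge products of polygons and simplices, and of
permutahedra occur. In particular, we construct neighborly permutahedra. For
arbitrary polytopes we bound the dimension in terms of the graph, and deduce
that almost all graphs are not polytopal in any dimension.
\end{abstract}

\maketitle

\section{Introduction}

For a $d$-polytope $P$ and $0\le k<d$, let $\D_k(P)$ be the set of dimensions
of all polytopes whose $k$-skeleton is isomorphic to that of $P$. In
Gr\"unbaum's terminology \cite[Ch.~12]{Gru}, $P$ is \emph{dimensionally
$k$-ambiguous} if $\D_k(P)\ne\{d\}$. Simplices are ambiguous because there are
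neighborly polytopes. So are cubes \cite{JZ}, products of even polygons
\cite{Zie,SZ}, products of simplices \cite{MPP}, and hypersimplices \cite{MP}.
In each case the polytope of smaller dimension was found by projecting a
suitable realization of $P$.

Extending an idea of Sanyal \cite{San}, R\"orig and Sanyal \cite{RS} and
Matschke, Pfeifle, and Pilaud \cite{MPP} found topological obstructions to such
projections. These are limits on one method of construction. They leave open
whether the desired polytopes can be obtained in another way. Accordingly,
\cite{MPP} distinguishes between $\delta_k(P)=\min\D_k(P)$ and the smallest
dimension $\dpr_k(P)$ that can be reached by a projection. The obstructions
concern only the second number. For the first, the standard bound is that of
van Kampen and Flores, $\delta_k(P)\ge\min\{d,2k+2\}$, which sees nothing of
the structure of $P$.

Our main result is that, from the $2$-skeleton on, there is no other way.

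\begin{thm*}
Let $P$ be a $d$-polytope and $2\le k<d$. Suppose that every $(k-2)$-face of
$P$ lies in exactly $d-k+2$ facets, as is the case if $P$ is simple. Then every
polytope with the $k$-skeleton of $P$ is an affine image of a realization of
$P$. Consequently $\delta_k(P)=\dpr_k(P)$ and
\[
   \D_k(P)=\{\dpr_k(P),\dots,d\}.
\]
\end{thm*}

Given a polytope $Q$ with the $k$-skeleton of $P$, we consider the functions on
its vertices that are affine on each $k$-face. A monodromy argument shows that
they form a space of dimension exactly $d+1$, however small $\dim Q$ is. They
serve as coordinates in $\R^d$, and the resulting object turns out to be
convex. Monodromy arguments of this kind are familiar from the lifting of
simple cell decompositions by one dimension (Whiteley \cite{Whi}, Rybnikov
\cite{Ryb}), and for cubes the local step is related to the consistency of nets
with planar quadrilaterals \cite{DS}. For convexity we adapt an argument of
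Joswig, Kaibel, and K\"orner \cite{JKK} on orientations with unique sinks.

We then study $\D_k(P)$ for three classes of simple polytopes.

\begin{asparaenum}
\item[\it Products of polygons.] Any product of at least three even polygons
has the $2$-skeleton of a $6$-polytope \cite{SZ}. For odd polygons, projections
are obstructed by \cite{RS}. We now obtain:

\noindent\emph{A polytope with the $2$-skeleton of a product of $r\ge2$ odd
polygons has dimension at least $r+2$.}

\item[\it Products of simplices and wedge products.] For $k\ge2$ and $r$ large
simplices, the dimension $2k+r+1$ attained in \cite{MPP} is optimal among all
polytopes. For wedge products we give a construction that matches the
obstruction of \cite{RS}.

\item[\it Permutahedra.] We add a new family to the list of ambiguous
polytopes. It attains the van Kampen--Flores bound, whereas associahedra are far
from doing so.

\noindent\emph{For $k\ge1$ and $d\ge 2k+2$, the $k$-skeleton of the
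$d$-dimensional permutahedron occurs precisely in the dimensions
$2k+2,\dots,d$. In particular, for $d\ge 4$ its graph is the graph of a
$4$-polytope.}
\end{asparaenum}

The main theorem does not settle the case $k=1$; see Remark~\ref{rem:graph}. For
polytopes that are far from simple, even the largest dimension compatible with
a graph is not evident. In Section~\ref{sec:graphs} we bound it and conclude
that \emph{almost all graphs are not the graph of any polytope}.

\section{Skeleta, projections, and liftings}

The \emph{$k$-skeleton} of a polytope is the poset of its faces of dimension at
most $k$. A \emph{realization} of $P$ is a polytope together with an
isomorphism of its face lattice with that of $P$. For a proper face $F$ we
write $P/F$ for the quotient polytope. Its faces are the $G/F$ with
$G\supseteq F$, and $\dim G/F=\dim G-\dim F-1$. For $F\neq\emptyset$ it is a
cross-section of the cone of $P$ at $F$, taken modulo the directions of $F$.
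Thus the affine functions on $G/F$ are the same as the affine functions on $G$
that vanish on $F$.

\subsection{Preserved faces}

We recall the notion of strict preservation from \cite{Zie}.

\begin{dfn}
A face $G$ of $P$ is \emph{strictly preserved} by an affine map $\pi$ if $\pi$
is injective on $G$, the image $\pi(G)$ is a face of $\pi(P)$, and
$P\cap\pi^{-1}(\pi(G))=G$. The map \emph{retains the $k$-skeleton} if it
strictly preserves all faces of dimension at most $k$. We let $\dpr_k(P)$ be the
least dimension of the image of a realization of $P$ under such a map.
\end{dfn}

The following facts are standard; cf.\ \cite{Zie} and \cite[Lem.~2.5]{RS}.

\begin{lem}\label{lem:proj}
Let $P\subset\R^d$ be a $d$-polytope, $0\le k<d$, and let $\pi$ be an affine map
whose linear part has kernel $U$.
\begin{compactenum}[\rm(i)]
\item A face $G$ is strictly preserved if and only if the outer normals of the
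facets containing $G$, restricted to $U$, positively span $U^*$.
\item If $\pi$ retains the $k$-skeleton, then $P$ and $\pi(P)$ have isomorphic
$k$-skeleta.
\item If $\pi$ retains the $k$-skeleton, then so does its restriction to any
face of dimension greater than $k$, and so does any affine map $\pi'$ with
$\pi=\pi''\circ\pi'$ for some affine $\pi''$.
\end{compactenum}
\end{lem}

\begin{proof}
The linear functions maximized exactly on $G$ are the strictly positive
combinations of the normals in (i). One of them descends to $\pi(P)$ if and only
if the restricted normals have a strictly positive dependence. Moreover, $\pi$
is injective on $G$ if and only if they span $U^*$. This proves (i).

For (ii), the map $G\mapsto\pi(G)$ embeds one skeleton into the other. A
$j$-face of $\pi(P)$ with $j\le k$ is the image of a face $H$ of $P$ of
dimension at least $j$. Any $j$-face of $H$ maps to a $j$-face contained in
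$\pi(H)$, hence onto $\pi(H)$. So the embedding is surjective. Part (iii) is
immediate from the definition.
\end{proof}

\subsection{The lifting theorem}

\begin{dfn}
A $d$-polytope $P$ is \emph{simple in dimension $s$} if $P/F$ is a simplex for
every proper face $F$ with $\dim F\ge s$; equivalently, every such $F$ lies in
exactly $d-\dim F$ facets.
\end{dfn}

For $s=0$ these are the simple polytopes, and hypersimplices are examples for
$s=1$. For $s<0$ the empty face is included, so $P$ is a simplex. If $0\le s<d$,
it suffices to check the faces of dimension $s$.

\begin{thm}\label{thm:lift}
Let $0\le k<d$, let $P$ be a $d$-polytope that is simple in dimension $k-2$, and
let $Q$ be a polytope whose $k$-skeleton is identified with that of $P$. Then
there are a realization $\tilde P$ of $P$ and an affine map
$\pi:\tilde P\to Q$ that takes every vertex to the corresponding vertex of $Q$.
The map $\pi$ retains the $k$-skeleton, and the pair $(\tilde P,\pi)$ is unique
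up to affine isomorphism.
\end{thm}

We use the same letter for corresponding faces of $P$ and $Q$. Affine functions
on a face always refer to its geometry in $Q$. Let $L=L_k(Q)$ be the space of
real functions on the vertex set that are affine on every face of dimension at
most $k$. It contains the affine functions on $Q$. A vertex $v$ defines the
evaluation functional $\tilde v\in L^*$, which lies in the affine hyperplane
$A=\{\varphi\in L^*:\varphi(1)=1\}$. The space of affine functions on $A$ is
$L$.

\begin{prop}\label{prop:lift}
Under the assumptions of Theorem~\ref{thm:lift}, $\dim L=d+1$, and the points
$\tilde v$ are the vertices of a realization of $P$ in $A$.
\end{prop}

\begin{proof}
We use induction on $k$. For $k\le1$ the polytope $P$ is a simplex and $L$
consists of all functions on $d+1$ vertices, so the claim holds. Let $k\ge2$.

\smallskip\noindent\emph{Step 1: Local spaces.}
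For a non-empty face $F$ with $\dim F<k$, let $L(F)$ be the space of families
$f=(f_G)$ of affine functions $f_G$ on the faces $G\supseteq F$ of dimension at
most $k$ that are compatible under restriction. The map $f\mapsto f_F$ is
surjective, since affine functions on $F$ extend to $Q$. Its kernel is
$L_{k'}(Q/F)$, where $k'=k-\dim F-1$. The polytopes $P/F$ and $Q/F$ have the same
$k'$-skeleton, we have $0\le k'<\dim P/F$, and $P/F$ is simple in dimension
$k'-2$. By induction,
\[
   \dim L(F)=(\dim F+1)+(d-\dim F)=d+1 .
\]
For a vertex $v$, induction also provides a realization $R_v$ of $P/v$ whose
space of affine functions is $L_{k-1}(Q/v)$.

For $v\in F$, the forgetful map $L(v)\to L(F)$ is an isomorphism. Indeed, an
element of its kernel vanishes at $v$, so it is an affine function on $R_v$. It
vanishes on all faces of $R_v$ that cover $F/v$. These faces affinely span
$R_v$, so the function is zero. Both spaces have dimension $d+1$.

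\smallskip\noindent\emph{Step 2: Monodromy.}
For every edge $vw$, the isomorphisms $L(v)\to L(vw)\leftarrow L(w)$ define a
transport from $L(v)$ to $L(w)$. We claim that transport around a $2$-face $F$
is the identity. For $k\ge3$ this holds because all spaces involved map
isomorphically and compatibly to $L(F)$.

Let $k=2$, so that $P$ is simple. An element $f\in L(v)$ is determined by its
values at $v$ and at the neighbors of $v$. Let $f'$ be the result of
transporting $f$ around $F$. The function $f_F$ does not change on the way, so
$f$ and $f'$ agree on $F$. Let $u\notin F$ be a neighbor of $v$, and let $H$ be
the $3$-face of $P$ that contains $F$ and $u$. Every vertex $w$ of $F$ has
exactly one neighbor $u_w$ in $H$ outside $F$. For an edge $ww'$ of $F$, the
vertices $u_w,w,w',u_{w'}$ lie in a common $2$-face. Hence the transported value
at $u_{w'}$ is determined by the values at $u_w,w,w'$. It follows that $f'(u)$
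depends only on $f_F$ and $f(u)$. In $Q$ we have $u\notin\aff F$, so some affine
function on $Q$ agrees with $f$ on $F$ and at $u$. That function is unchanged by
the transport. Therefore $f'(u)=f(u)$, which proves the claim.

Since $d\ge3$, the $2$-skeleton of $P$ is simply connected. So transport is
independent of the path, and every element of $L(v)$ extends uniquely to a
collection of elements $f^w\in L(w)$ that match along all edges. For a face $G$
of dimension at most $k$, the function $f^w_G$ does not depend on $w\in G$,
because the graph of $G$ is connected. Thus $L\to L(v)$ is an isomorphism, and
$\dim L=d+1$.

\smallskip\noindent\emph{Step 3: Convexity.}
Let $T_v$ be the cone generated by the vectors $\tilde w-\tilde v$ for the
neighbors $w$ of $v$. By Step 2, the space $\{f\in L:f(v)=0\}$ is identified with
$L_{k-1}(Q/v)$. On this space, $\tilde w-\tilde v$ is a positive multiple of the
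evaluation at the vertex $vw/v$. Hence $T_v$ is the cone over $R_v$. Moreover,
the vertices of a $2$-face satisfy the same affine dependences in $A$ as in $Q$.
So every $2$-face lifts to a convex polygon in $A$.

Let $f\in L$ be non-constant on every edge. We show that $f$ has only one local
minimum on the graph of $P$. Insert the vertices in order of increasing $f$,
breaking ties arbitrarily, and follow the components of the induced subgraph.
A local minimum creates a new component. Let $v$ be any other vertex. Its lower
neighbors correspond to the vertices of $R_v$ in an open halfspace, and these
induce a connected subgraph of $R_v$. If two lower neighbors are adjacent in
$R_v$, they are the neighbors of $v$ in a $2$-face. On this convex polygon $v$ is
a strict local maximum of $f$, hence the unique maximum. So the two neighbors
are joined by a path of vertices below $v$. Thus all lower neighbors of $v$
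already lie in one component, and components never merge. As the graph of $P$ is
connected, there is only one local minimum.

In particular, every generic $f$ that increases along all edges at $v$ attains
its minimum at $v$. Such functions are dense in the dual cone of $T_v$, so all
points $\tilde w$ lie in $\tilde v+T_v$. Therefore $\tilde v$ is a vertex of
$\tilde P=\conv\{\tilde w\}$, and the cone of $\tilde P$ at $\tilde v$ is $T_v$.
If $\tilde v=\tilde w$, then $T_v=T_w$, so $v$ and $w$ are local minima of a
common generic function, and $v=w$. The edges of $\tilde P$ at $\tilde v$ run
along the extreme rays of $T_v$, and so they end at the lifts of the neighbors
of $v$. Hence $\tilde P$ has the graph of $P$.

\smallskip\noindent\emph{Step 4: Faces.}
For any face $F$ of $P$ and a vertex $v\in F$, let $\tilde F_v$ be the face of
$\tilde P$ at $\tilde v$ that corresponds to the face $F/v$ of $R_v$. Every
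non-empty face of $\tilde P$ has this form. For a $2$-face $G$, the face
$\tilde G_v$ is the intersection of $\tilde P$ with the plane of the lifted
polygon, so it does not depend on $v$. Now let $vw$ be an edge of $F$. The faces
$\tilde F_v$ and $\tilde F_w$ both contain the edge $\tilde v\tilde w$, and they
contain the same $2$-faces through it, namely the lifts of the $2$-faces $G$ with
$vw\subset G\subseteq F$. So they are equal. Thus $\tilde F=\tilde F_v$ is
independent of $v$. It contains the lifts of all vertices of $F$, and its edges
at these vertices are the lifts of the edges of $F$. Since the graph of
$\tilde F$ is connected, it has no other vertices. Hence the faces of $\tilde P$
and of $P$ have the same vertex sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
The coordinate functions of $Q$ belong to $L$. They define an affine map $\pi$
on $A$ that takes each $\tilde v$ to the vertex $v$ of $Q$. Let $G$ be a face of
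$Q$ of dimension at most $k$. Its preimage in $\tilde P$ is the face with the
same vertices, and this face has the same dimension. So it is strictly
preserved. If $(P',\pi')$ is another such pair, then $\pi'$ is an affine
isomorphism on every face of dimension at most $k$. So the affine functions on
$P'$ form a subspace of $L$ of dimension $d+1$, which is all of $L$. This gives
uniqueness.
\end{proof}

\subsection{The range of dimensions}

\begin{cor}\label{cor:range}
Let $2\le k<d$ and let $P$ be a $d$-polytope that is simple in dimension $k-2$.
Then
\[
    \D_k(P)=\{\dpr_k(P),\dots,d\}.
\]
The polytope $P$ is dimensionally $k$-ambiguous if and only if, for some
realization and some vector $u$, every $k$-face lies in two facets whose outer
normals $a,a'$ satisfy $a\cdot u>0>a'\cdot u$.
\end{cor}

\begin{proof}
One inclusion is Theorem~\ref{thm:lift}. For the other, factor an optimal
projection through a space of any intermediate dimension and apply
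Lemma~\ref{lem:proj}(ii) and (iii). So $P$ is ambiguous exactly if some
projection with one-dimensional kernel retains the $k$-skeleton. Now use
Lemma~\ref{lem:proj}(i).
\end{proof}

By Lemma~\ref{lem:proj}(iii), lower bounds pass from a face to the whole
polytope.

\begin{cor}\label{cor:face}
If $P$ is simple and $F$ is a face with $2\le k<\dim F$, then
$\delta_k(P)\ge\dpr_k(F)$. \qed
\end{cor}

\begin{rem}\label{rem:graph}
Let $P$ be simple and suppose that $Q$ only has the graph of $P$. If the vertices
of each $2$-face of $P$ are coplanar in $Q$, then they form a convex polygon in
the correct order, since its sides are edges of $Q$. Also, any three edges at a
vertex of $Q$ are linearly independent. The proof for $k=2$ uses nothing else
about $Q$, so $Q$ is again a projection of a realization of $P$. We do not know
whether $\delta_1(P)=\dpr_1(P)$ for all simple polytopes. In particular, we do
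not exclude a $4$-polytope with the graph of a product of many odd polygons. In
such a polytope, some $2$-face of the product would have to be non-planar.
\end{rem}

\section{Products of polygons}

By Theorem~\ref{thm:lift}, every polytope with the $2$-skeleton of a cube is a
projection of a combinatorial cube. This includes all neighborly cubical
polytopes of dimension at least $6$, however they were constructed. The same
holds for products of polygons. For odd polygons we can use the following
obstruction.

\begin{thm}[{R\"orig and Sanyal \cite[Cor.~3.6]{RS}}]\label{thm:RS}
If $P$ is a product of $r$ odd polygons and $0\le k<2r$, then
$\dpr_k(P)\ge r+1+\lfloor k/2\rfloor$.
\end{thm}

Together with Corollary~\ref{cor:face} it gives a bound in which projections no
longer appear.

\begin{thm}\label{thm:odd}
Let $P$ be a simple polytope with a face that is combinatorially a product of
$r$ odd polygons, and let $2\le k<2r$. Then every polytope with the $k$-skeleton
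of $P$ has dimension at least $r+1+\lfloor k/2\rfloor$. \qed
\end{thm}

The faces of the $d$-dimensional associahedron correspond to the dissections of
a $(d+3)$-gon. A dissection into $r$ pentagons and some triangles exists whenever
$3r\le d+1$, and the corresponding face is a product of $r$ pentagons.

\begin{cor}\label{cor:asso}
For $d\ge5$, every polytope with the $2$-skeleton of the $d$-dimensional
associahedron has dimension at least $\lfloor\frac{d+1}{3}\rfloor+2$. \qed
\end{cor}

\section{Products of simplices and wedge products}

Let $\Delta_n$ denote the $n$-simplex. Matschke, Pfeifle, and Pilaud
\cite[Sect.~1]{MPP} proved that
\begin{equation}\label{eq:MPP}
   \dpr_k(\Delta_{n_1}\times\dots\times\Delta_{n_r})=2k+r+1
   \quad\text{if all } n_i\ge2 \text{ and }
   0\le k\le\sum_{i=1}^r\Big\lfloor\frac{n_i-2}{2}\Big\rfloor .
\end{equation}
For equal factors the lower bound is also \cite[Thm.~4.5]{RS}.
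Corollary~\ref{cor:range} now determines the dimensions of all
prodsimplicial-neighborly polytopes in this range with $k\ge 2$.

\begin{thm}
Let all $n_i\ge2$ and $2\le k\le\sum_i\lfloor\frac{n_i-2}{2}\rfloor$. An
$e$-polytope with the $k$-skeleton of
$\Delta_{n_1}\times\dots\times\Delta_{n_r}$ exists if and only if
$2k+r+1\le e\le n_1+\dots+n_r$. \qed
\end{thm}

We turn to the wedge products of R\"orig and Ziegler \cite{RZ}. Let $P$ be a
simple polytope with $r$ facets and put $c=r-\dim P$. In suitably scaled slack
coordinates,
\[
   P=\Big\{z\in\R^r_{\ge0}:\ \sum_i z_i=1,\ \sum_i z_ip_i=0\Big\},
\]
where $p_1,\dots,p_r$ affinely span $\R^{c-1}$. Since $P$ is simple, the origin
is not in the convex hull of fewer than $c$ of these points. The \emph{wedge
product} of $P$ and $\Delta_{n-1}$ is obtained by repeating each point $n$ times:
\[
   W_n(P)=\Big\{y\in\R^{r\times n}_{\ge0}:\ \sum_{i,j}y_{ij}=1,\
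   \sum_{i,j}y_{ij}\,p_i=0\Big\}.
\]
It is a simple polytope of dimension $rn-c$. Its vertices correspond to the
$c$-sets of indices whose points contain the origin in the interior of their
convex hull. So its combinatorial type does not change if the $rn$ points are
perturbed independently. On an $l$-face, exactly $c+l$ coordinates are not
identically zero.

The following construction uses clusters on the moment curve, as is done for
products of simplices in \cite{MPP}.

\begin{prop}\label{prop:wedge}
If $\dim P\le c+2k+1$ and $k<rn-c$, then $\dpr_k(W_n(P))\le c+2k+1$.
\end{prop}

\begin{proof}
Put $D=2(c+k)$. The assumption says that $r-1\le D$, so there is a polynomial map
$g:\R\to\R^{c-1}$ of degree at most $D$ with $g(i)=p_i$ for $i=1,\dots,r$. Choose
distinct numbers $t_{ij}$ close to $i$, and replace the $j$-th copy of $p_i$ by
$g(t_{ij})$. This gives a realization $W$ of $W_n(P)$. Define
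\[
   \pi(y)=\sum_{i,j}y_{ij}\,(t_{ij},t_{ij}^2,\dots,t_{ij}^D)\in\R^D .
\]
The affine functions on $\R^D$ correspond to the polynomials $q$ of degree at
most $D$, and they pull back to $\sum y_{ij}\,q(t_{ij})$. The $c-1$ components of
$g$ give functions that vanish on $\pi(W)$. Together with the constant $1$ they
are linearly independent. So $\dim\pi(W)\le D-(c-1)=c+2k+1$.

Let $G$ be a face of dimension at most $k$, and let $J$ be the set of coordinates
that do not vanish on it. Then $|J|\le c+k$. The polynomial
$\prod_{(i,j)\in J}(t-t_{ij})^2$ gives an affine function whose pullback is
non-negative on $W$ and vanishes exactly on $G$. The map $\pi$ is injective on
$G$, because at most $D+1$ points on the moment curve are affinely independent.
Hence $G$ is strictly preserved.
\end{proof}

\begin{thm}\label{thm:wedge}
Let $P$ be a simple polytope with $r$ facets and $c=r-\dim P$. If
$2\le k\le c\lfloor\frac{n-3}{2}\rfloor$ and $\dim P\le c+2k+1$, then
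\[
   \D_k(W_n(P))=\{c+2k+1,\dots,rn-c\}.
\]
\end{thm}

\begin{proof}
The fiber of $y\mapsto(\sum_jy_{ij})_i$ over a vertex of $P$ is a face of
$W_n(P)$, and it is a product of $c$ copies of $\Delta_{n-1}$. So
$\delta_k(W_n(P))\ge c+2k+1$ by \eqref{eq:MPP} and Corollary~\ref{cor:face}. Now
apply Proposition~\ref{prop:wedge} and Corollary~\ref{cor:range}.
\end{proof}

For an $r$-gon $P$ we have $c=r-2$, and the condition on $\dim P$ always holds.
For $r\ge4$ and $n\ge3$, the bound $\dpr_k(W_n(P))\ge r+2k-1$ is proved in
\cite[Thm.~5.6]{RS} in the larger range
$2\le k\le r\lfloor\frac{n-3}{2}\rfloor+2$. By Proposition~\ref{prop:wedge} it is
sharp, and $\delta_k(W_n(P))=r+2k-1$ throughout that range.

\section{Permutahedra}

For a $d$-polytope $X$, let $\Omega(X)$ be the dual of the barycentric
subdivision of its boundary. This is a simple $d$-polytope \cite{ES}. Its facets
correspond to the non-empty proper faces $F$ of $X$, and its vertices correspond
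to the flags $F_1\subset\dots\subset F_d$, where $F_j$ has \emph{rank}
$\rho(F_j)=\dim F_j+1=j$. For a simplex we get the permutahedron, and for a
cross-polytope the permutahedron of type $B$.

\begin{thm}\label{thm:perm}
Let $k\ge0$. Let $X$ be a polytope of dimension $d\ge2k+2$ that arises from a
polytope of dimension at most $2k+2$ by taking pyramids, bipyramids, and prisms
in any order. Then $\dpr_k(\Omega(X))=2k+2$. If $k\ge1$, then
$\D_k(\Omega(X))=\{2k+2,\dots,d\}$.
\end{thm}

We build $\Omega(X)$ one dimension at a time, as a subdivided version of a
deformed product \cite{AZ} with a segment. As in \cite{SZ}, the facet normals at
each vertex are controlled by the Gale diagram of a cyclic polytope. The
following invariant carries this control through the induction.

\begin{dfn}
Let $T=\{x\in\R^d:a_F\cdot x\le h_F\}$ realize $\Omega(X)$, and let
$1\le r\le d$. A \emph{frame of size $r$} consists of vectors
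$u_1,\dots,u_{r-1}\in\R^d$ and a real number $y_F$ for every facet, subject to the
following condition. Put
\[
    m_F=(a_F\cdot u_1,\dots,a_F\cdot u_{r-1},\,y_F)\in\R^r .
\]
Then for every flag, all maximal minors of the matrix with columns
$(-1)^jm_{F_j}$, $j=1,\dots,d$, are positive.
\end{dfn}

\begin{lem}\label{lem:frame}
If $T$ has a frame of size $r=d-2k-1$, then the projection along
$U=\operatorname{span}(u_1,\dots,u_{r-1})$ retains the $k$-skeleton, and its image
has dimension $2k+2$.
\end{lem}

\begin{proof}
The $u_i$ are linearly independent, so the image has dimension $d-r+1=2k+2$. The
facets containing a face of dimension at most $k$ arise from a flag by deleting
at most $k$ members. With each deleted index, delete one neighboring index if
necessary, so that the remaining indices still alternate in parity. We find
$r+1=d-2k$ remaining indices $j_0<\dots<j_r$ of alternating parity. By Cramer's
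rule,
\[
   \sum_{l=0}^r(-1)^{l+j_l}\mu_l\,m_{F_{j_l}}=0,
\]
where the $\mu_l>0$ are maximal minors. All coefficients have the same sign, so
these vectors positively span $\R^r$. Their first $r-1$ coordinates therefore
positively span $\R^{r-1}$, and Lemma~\ref{lem:proj}(i) applies.
\end{proof}

\begin{lem}\label{lem:step}
Let $X'$ be the pyramid, the bipyramid, or the prism over $X$. If some
realization of $\Omega(X)$ has a frame of size $r$, then some realization of
$\Omega(X')$ has a frame of size $r+1$.
\end{lem}

\begin{proof}
Replacing $X$ by its dual does not change $\Omega(X)$, but reverses all flags.
This multiplies all minors by one common sign, which can be absorbed into the
$y_F$. A prism is dual to a bipyramid over the dual, so it suffices to treat
pyramids and bipyramids.

\smallskip\noindent\emph{The realization.}
Write $F^\pm$ for the join of a face $F\ne X$ with one of the two apexes. For the
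pyramid only the sign $+$ occurs. Extend each flag of $X$ by $F_0=\emptyset$ and
$F_{d+1}=X$. The flags of $X'$ are
\begin{equation}\label{eq:flag}
   F_1\subset\dots\subset F_i\subset F_i^\pm\subset\dots\subset F_d^\pm
   \qquad(0\le i\le d).
\end{equation}
For the pyramid there are also the flags $F_1\subset\dots\subset F_{d+1}$, which
we regard as the case $i=d+1$.

Set $a_F$, $h_F$, $y_F$, and $m_F$ equal to zero for $F\in\{\emptyset,X\}$. Let
$\varepsilon>0$ and $0<\tau_d<\dots<\tau_1<\tau_0$. Define
$T'\subset\R^d\times\R$ by the inequalities
\begin{align*}
   F:&\quad a_F\cdot x+y_Ft\le h_F &&(F\ne\emptyset,X),\\
   F^\pm:&\quad a_F\cdot x+y_Ft+\varepsilon(\pm t-\tau_{\rho(F)})\le h_F
   &&(F\ne X),\\
   X:&\quad -\varepsilon t\le0 &&(\text{pyramid only}).
\end{align*}
The coordinate $t$ ranges over $[0,\tau_0]$ or $[-\tau_0,\tau_0]$. The slice at
height $t$ is given by
\[
   a_F\cdot x\le h_F-y_Ft-\varepsilon\max\{0,|t|-\tau_{\rho(F)}\}.
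\]
Since $T$ is simple, every slice has the combinatorial type of $T$ once $\tau_0$
is small. A vertex of $T'$ is a vertex of its slice. At the vertex of a slice that
belongs to the flag $(F_j)$, exactly $d$ inequalities are tight, unless
$t=\pm\tau_i$, or $t=0$ in the case of the pyramid. At these heights the tight
inequalities are those listed in \eqref{eq:flag}, and they are linearly
independent. Thus $T'$ is simple and realizes $\Omega(X')$.

\smallskip\noindent\emph{The frame.}
Take the vectors $(u_1,0),\dots,(u_{r-1},0),(0,1)$ and, for large $N$, the numbers
\[
   y'_F=(-1)^{\rho(F)}N^{\rho(F)},\qquad
   y'_{F^\pm}=(-1)^{\rho(F)+1}N^{-\rho(F)} .
\]
The minors depend continuously on $\varepsilon$ and do not depend on the
$\tau_j$. So it is enough to show that they are positive at $\varepsilon=0$ for
large $N$; then we choose $N$, $\varepsilon$, and the $\tau_j$ in this order. Put
$b_j=(-1)^jm_{F_j}$. At $\varepsilon=0$ the matrix of the flag \eqref{eq:flag} is
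\[
   \left(\begin{array}{ccc|ccc}
      b_1&\cdots&b_i&-b_i&\cdots&-b_d\\
      N&\cdots&N^i&N^{-i}&\cdots&N^{-d}
   \end{array}\right).
\]
Select $p$ columns on the left and $q$ on the right, with $p+q=r+1$, and expand
the determinant along the last row.

Suppose $p>0$. Among the terms from the left, the highest power of $N$ belongs to
the last selected column on the left. After its removal no $b_j$ is repeated, and
neither of the zero vectors $b_0,b_{d+1}$ is present. So its cofactor is
$(-1)^{r+1+p}(-1)^q=1$ times a maximal minor of the old frame. Hence the terms
from the left have a positive sum for large $N$.

Suppose $q>0$. Among the terms from the right, the highest power of $N$ belongs to
the first selected column on the right. For the same reason, its cofactor is
$(-1)^{r+1+p+1}(-1)^{q-1}=1$ times a maximal minor of the old frame. So these terms
have a positive sum as well, and the determinant is positive.
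\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perm}]
After performing the first few operations, we may assume that the initial
polytope $X_0$ has dimension exactly $2k+2$. Any realization of $\Omega(X_0)$ has
the frame $y_F=(-1)^{\rho(F)}$ of size $1$. By Lemma~\ref{lem:step}, some
realization of $\Omega(X)$ has a frame of size $d-2k-1$. Lemmas~\ref{lem:frame}
and~\ref{lem:proj} yield projections that retain the $k$-skeleton in all
dimensions $2k+2,\dots,d$. Smaller dimensions are excluded by the van
Kampen--Flores theorem \cite[Ch.~11]{Gru}. For $k\ge1$, larger dimensions are
excluded because the graph is $d$-regular.
\end{proof}

Thus, for $d\ge 6$, the $2$-skeleton of the $d$-dimensional permutahedron occurs
in dimension $6$, whereas that of the associahedron needs dimension greater than
$d/3$ by Corollary~\ref{cor:asso}.

\section{Graphs without large cliques}\label{sec:graphs}

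We finally drop all assumptions of simplicity. Blind and Blind \cite{BB} proved
that a $d$-polytope without triangular faces has at least $2^d$ vertices. We
prove a bound of the same kind when only a large simplex is forbidden.

\begin{lem}\label{lem:split}
Let $v$ be a vertex of a $d$-polytope in $\R^d$, and let $f$ be a linear
function. There are faces $G^+$ and $G^-$ containing $v$, with
$\dim G^++\dim G^-\ge d$, such that $v$ minimizes $f$ on $G^+$ and maximizes $f$
on $G^-$.
\end{lem}

\begin{proof}
Let $C$ be the cone of linear functions that attain their minimum at $v$. It is
pointed and full-dimensional, so the polyhedron $C\cap(f+C)$ has a vertex $g$. Put
$h=g-f\in C$. Let $G^-$ and $G^+$ be the faces on which $g$ and $h$, respectively,
are minimal. Since $f=g-h$, the vertex $v$ is extremal on them as required. The
functions $g$ and $h$ lie in the relative interiors of faces of $C$ of dimensions
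$d-\dim G^-$ and $d-\dim G^+$. As $g$ is a vertex, the linear spans of these two
faces meet only in $0$. So their dimensions add up to at most $d$.
\end{proof}

\begin{thm}\label{thm:clique}
Let $s\ge2$, $j\ge0$, and $t\ge1$ be integers. A polytope with at most $s^j$
vertices, none of whose faces is a $t$-simplex, has dimension at most
\[
    \beta(j,t)=s\binom{j+t-1}{j}-s .
\]
\end{thm}

\begin{proof}
We use induction on $j+t$. For $j=0$ or $t=1$ the polytope is a point. Otherwise
$\beta(j,t)=\beta(j-1,t)+\beta(j,t-1)+s$, and we may assume that the dimension $d$
is at least $s$. Take a chain of faces $P_d\supset\dots\supset P_{d-s}$ with
$\dim P_i=i$. For some $i>d-s$, at most $s^{j-1}$ vertices of $P_i$ lie outside
$P_{i-1}$. Choose a generic linear function that is larger on these vertices than
on $P_{i-1}$, and let $v$ be the lowest of them.

Apply Lemma~\ref{lem:split} to $P_i$ and $v$. The face $G^+$ avoids $P_{i-1}$, so
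$\dim G^+\le\beta(j-1,t)$. The face $G^-$ is a pyramid with apex $v$ over a
possibly empty face of $P_{i-1}$. This base has no $(t-1)$-simplex as a face, so
$\dim G^-\le\beta(j,t-1)+1$. Now $d-s+1\le i\le\dim G^++\dim G^-$ gives
$d\le\beta(j,t)$.
\end{proof}

In a fixed dimension there are few polytopes, by the sign-pattern argument of
Goodman and Pollack \cite{GP} and Alon \cite{Alon}. Theorem~\ref{thm:clique} lets
us apply that argument to all dimensions at once.

\begin{cor}
Among the graphs on $n$ labeled vertices, the proportion of those that are the
graph of a polytope of some dimension tends to $0$ as $n\to\infty$.
\end{cor}

\begin{proof}
Almost all graphs have no clique of size $t=\lceil3\log_2n\rceil$. By
Theorem~\ref{thm:clique} with $j=3$ and $s=\lceil n^{1/3}\rceil$, a polytope with
such a graph has dimension $d=O(n^{1/3}\log^3n)$. The face lattice of a
$d$-polytope with $n$ labeled vertices is determined by the orientations of the
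$n^{d+1}$ ordered $(d+1)$-tuples of vertices. These are the signs of polynomials of
degree at most $d$ in $dn$ variables. For $m\ge\ell\ge2$, any $m$ polynomials of
degree at most $d$ in $\ell$ variables have at most $(50dm/\ell)^\ell$ sign patterns
\cite[Thm.~6.2.1]{Mat}. So there are at most $(50n^d)^{dn}$ face lattices. Summing
over the admissible $d$ gives $\exp(O(n^{5/3}\log^7n))$ graphs, which is
$o\big(2^{\binom n2}\big)$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Alon} N.~Alon, \emph{The number of polytopes, configurations and real
matroids}, Mathematika 33 (1986), 62--71.

\bibitem{AZ} N.~Amenta and G.~M.~Ziegler, \emph{Deformed products and maximal
shadows of polytopes}, in: Advances in Discrete and Computational Geometry,
Contemp. Math. 223, Amer. Math. Soc., 57--90.

\bibitem{BB} G.~Blind and R.~Blind, \emph{Convex polytopes without triangular
faces}, Israel J. Math. 71 (1990), 129--134.

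\bibitem{DS} A.~Doliwa and P.~M.~Santini, \emph{Multidimensional quadrilateral
lattices are integrable}, Phys. Lett. A 233 (1997), 365--372.

\bibitem{ES} G.~Ewald and G.~C.~Shephard, \emph{Stellar subdivisions of boundary
complexes of convex polytopes}, Math. Ann. 210 (1974), 7--16.

\bibitem{GP} J.~E.~Goodman and R.~Pollack, \emph{Upper bounds for configurations
and polytopes in $\R^d$}, Discrete Comput. Geom. 1 (1986), 219--227.

\bibitem{Gru} B.~Gr\"unbaum, \emph{Convex Polytopes}, 2nd ed., Springer, 2003.

\bibitem{JKK} M.~Joswig, V.~Kaibel, and F.~K\"orner, \emph{On the $k$-systems of a
simple polytope}, Israel J. Math. 129 (2002), 109--117.

\bibitem{JZ} M.~Joswig and G.~M.~Ziegler, \emph{Neighborly cubical polytopes},
Discrete Comput. Geom. 24 (2000), 325--344.

\bibitem{MP} L.~Mart\'inez-Sandoval and A.~Padrol, \emph{The convex dimension of
hypergraphs and the hypersimplicial Van Kampen--Flores theorem}, arXiv:1909.01189.

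\bibitem{Mat} J.~Matou\v{s}ek, \emph{Lectures on Discrete Geometry}, Springer, 2002.

\bibitem{MPP} B.~Matschke, J.~Pfeifle, and V.~Pilaud,
\emph{Prodsimplicial-neighborly polytopes}, Discrete Comput. Geom. 46 (2011),
100--131; arXiv:0908.4177.

\bibitem{RS} T.~R\"orig and R.~Sanyal, \emph{Non-projectability of polytope
skeleta}, Adv. Math. 229 (2012), 79--101. Numbering as in arXiv:0908.0845.

\bibitem{RZ} T.~R\"orig and G.~M.~Ziegler, \emph{Polyhedral surfaces in wedge
products}, arXiv:0908.3159.

\bibitem{Ryb} K.~Rybnikov, \emph{Stresses and liftings of cell-complexes},
Discrete Comput. Geom. 21 (1999), 481--517.

\bibitem{San} R.~Sanyal, \emph{Topological obstructions for vertex numbers of
Minkowski sums}, J. Combin. Theory Ser. A 116 (2009), 168--179.

\bibitem{SZ} R.~Sanyal and G.~M.~Ziegler, \emph{Construction and analysis of
projected deformed products}, Discrete Comput. Geom. 43 (2010), 412--435.

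\bibitem{Whi} W.~Whiteley, \emph{$3$-diagrams and Schlegel diagrams of simple
$4$-polytopes}, preprint, 1994.

\bibitem{Zie} G.~M.~Ziegler, \emph{Projected products of polygons}, Electron. Res.
Announc. Amer. Math. Soc. 10 (2004), 122--134.

\end{thebibliography}

\end{document}
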